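# Mixed-State Phases with Non-Invertible Symmetries: Complete Classification from the Area Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the phases of 1+1d mixed states with a strong fusion category symmetry $\mathcal S$. The states are only assumed to be periodic, to cluster on symmetric observables, and to obey an area law for the mutual information. Each such state determines a condensable algebra in the Drinfeld center $\mathcal Z(\mathcal S)$. We prove that strongly symmetric local channels convert one state into another if and only if the algebra of the target embeds in that of the source. When it does, a circuit of depth two suffices. When it does not, the error stays above a constant at every distance beyond the light cone. States with isomorphic algebras are related by a locally reversible circuit, and every algebra occurs. This proves, in 1+1d and for a larger class of states, the recently proposed SymTFT classification of mixed phases and of the channels between them.

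## I. Introduction

The Symmetry Topological Field Theory (SymTFT) organizes the phases of a 1+1d system with fusion category symmetry $\mathcal S$ by anyon condensation in the Drinfeld center $\mathcal Z=\mathcal Z(\mathcal S)$. For pure states, Lagrangian algebras label gapped phases [1], and the remaining condensable algebras label gapless ones [2].

Schäfer-Nameki, Tiwari, Warman and Zhang [3] extended this approach to mixed states by applying it to the Choi state. They derived necessary conditions on a Lagrangian algebra of $\mathcal Z\boxtimes\overline{\mathcal Z}$, and conjectured that each solution gives a distinct mixed phase. Group symmetries were treated at the same time in [4,5].

The most complete picture so far is due to Wen, Warman, Divi, Else and Schäfer-Nameki [6]. They relate these doubled descriptions to condensable algebras $\mathcal A$ of $\mathcal Z$, construct a state $\rho_{\mathcal A}$ for each, and obtain a channel $\rho_{\mathcal A'}\to\rho_{\mathcal A}$ from each algebra map $\mathcal A\to\mathcal A'$. They propose that these algebras classify all states with finite correlation and Markov lengths, and that every symmetric local channel gives an algebra map.

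These constructions start from an algebra and produce a representative state. A classification also needs the opposite direction. One must extract an algebra from an arbitrary state, and show that the state has no further invariant. For pure states, an algebra invariant under symmetric unitary circuits was constructed in [7]; see also [8]. For mixed states, channel equivalences have been established for particular matrix product families [9].

The goal of this work is to supply both steps for general mixed states. Sec. II fixes the setting, Sec. III constructs the algebra, and Sec. IV proves the classification. Examples are given in Sec. V.

### A. Summary of Results

We work on the infinite chain with the area-law states of Sec. II C. Each such state $\omega$ has a condensable algebra, its **condensate**, which records its long-range string order. We write $\omega\Phi$ for the state after a circuit $\Phi$, and $\|\cdot\|_N$ for the largest trace distance on an interval of $N$ sites.

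**Theorem.** Let $\omega,\omega'$ be area-law states on the same chain, with condensates $\mathcal A,\mathcal A'$.

1. **Conversion.** Suppose $\mathcal A$ embeds in $\mathcal A'$. For every $\ell$ there is a symmetric circuit $\Phi$ of depth two, with gates on at most $6\ell$ sites, such that for all $N$
$$\|\omega'\Phi-\omega\|_N\le(1+N/\ell)\,\varepsilon(\ell),\qquad \varepsilon(\ell)\searrow0 .\tag{1.1}$$
2. **Reversibility.** If $\mathcal A\cong\mathcal A'$, this circuit is locally reversible, with an error of the same form.
3. **Obstruction.** Suppose $\mathcal A$ does not embed in $\mathcal A'$. There are $\delta>0$ and $n_0$ such that every symmetric circuit of range $\Lambda$ has $\|\omega'\Phi-\omega\|_N\ge\delta$ for all $N\ge2\Lambda+n_0$.
4. **Realization.** Every condensable algebra is the condensate of an area-law state.

Write $\omega'\to\omega$ if circuits of range $o(N)$ achieve $\|\omega'\Phi-\omega\|_N\to0$. Taking $\ell=\lceil\sqrt N+N\varepsilon(\lfloor\sqrt N\rfloor)^{1/2}\rceil$ in (1.1) gives

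$$\boxed{\ \omega'\to\omega\iff\mathcal A\hookrightarrow\mathcal A'\ }\tag{1.2}$$

Mutual embeddings are isomorphisms, so **phases are in bijection with isomorphism classes of condensable algebras**. Two-way connectivity [10] and local reversibility [11] define the same phases. For finite correlation and Markov lengths, range $O(\log^3N)$ suffices (Appendix B).

The proof adapts three known ideas: observables at infinity [12], the passage from an area law to the split property [13], and the patching of states by recovery maps [14]. The main new step is the factorization (3.7) of all string correlators through the condensate, in trace norm.

### B. A Key Example

Take a qubit chain with $U=\prod_iX_i$, so that $\mathcal Z$ is the toric code. The condensable algebras are $1\oplus e$, $1\oplus m$ and $1$. They are the condensates of the GHZ state, of $|+\cdots+\rangle$, and of $\rho\propto1+U$. The last state has strong-to-weak spontaneous symmetry breaking (SWSSB).

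The theorem says that there is no fourth phase, however slowly correlations decay. An area-law state with neither $e$ nor $m$ order is locally reversibly connected to the SWSSB state.

The circuit first overwrites long blocks with the target state, leaving any excess charge next to each block. It then repairs the regions between the blocks. A symmetric repair cannot change the charge of its region, so it succeeds only if the strings crossing that region already have the right expectation values. The embedding of condensates guarantees this.

## II. Mixed States, String Operators and Channels

### A. String Operators

An anyon chain with symmetry $\mathcal S$ is specified by a unitary fusion category $\mathcal C$ with $\mathcal Z(\mathcal C)=\mathcal Z$ and a site object $V\in\mathcal C$. We assume that $V$ contains every simple object, after grouping sites if necessary. For an on-site group $G$, one has $\mathcal C=\mathsf{Rep}(G)$ and $V$ is the local Hilbert space.

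For a finite interval $I$ and $a,b\in\mathcal Z$, set [15]
$$\mathcal O_I(a,b)=\mathrm{Hom}_{\mathcal C}(V^{\otimes I}\otimes a,\;V^{\otimes I}\otimes b).\tag{2.1}$$
Sites are added on the left by tensoring with $1_V$, and on the right by using the half-braidings of $a$ and $b$. For infinite $I$ we take the union, and $\mathcal O=\mathcal O_{\mathbb Z}$. We write $I^{+r}$ for $I$ enlarged by $r$ sites on each side.

The symmetric operators are $\mathcal O^0_I=\mathcal O_I(1,1)$. An element $x\in\mathcal O(1,a)$ is an endpoint of an $a$ line, and two endpoints give a patch operator $x^\dagger y$.

**Algebras in $\mathcal Z$.** We use the following language from [16].

- A C\*-algebra $B$ in $\mathcal Z$ is a C\*-category with morphism spaces $B(a,b)$, containing the morphisms of $\mathcal Z$ and carrying compatible functors $x\mapsto x\otimes1_c$. We put $B^0=B(1,1)$.
- Bending lines identifies $B(a,b)$ with $B(1,b\otimes\bar a)$. The product of $x\in B(1,a)$ and $y\in B(1,b)$ is $x\cdot y=(x\otimes1_b)y$.
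- A map $B\to B'$ is a family of linear maps commuting with the morphisms of $\mathcal Z$ and with $\otimes1_c$. It is unital completely positive (ucp) if it is unital and positive on every $B(a,a)$.
- A state on $B^0$ extends uniquely to a ucp map from $B$ to the unit algebra.

Each $\mathcal O_I$ with $I$ finite is such an algebra. If $x$ lies to the left of $y$, naturality of the half-braiding gives
$$y\cdot x=\beta_{a,b}\,(x\cdot y),\tag{2.2}$$
where $\beta$ is the braiding of $\mathcal Z$.

A **condensable algebra** is a C\*-algebra $\mathcal A$ in $\mathcal Z$ with finite-dimensional morphism spaces and $\mathcal A^0=\mathbb C$, in which (2.2) holds for all pairs. These are the connected commutative Q-systems, with $\mathcal A(a,b)=\mathrm{Hom}_{\mathcal A}(\mathcal A\otimes a,\mathcal A\otimes b)$ [16]. An embedding is an injective unital \*-homomorphism.

The braided tensor product $B\otimes B'$ is generated by $B$ and $B'$ subject to (2.2). For condensable $\mathcal A$, the multiplication $\mu:\mathcal A^{\otimes k}\to\mathcal A$ is a \*-homomorphism. We need three standard facts, derived in Appendix A.

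**(F1)** Tensor products of ucp maps are ucp.

**(F2)** Let $I_1<\dots<I_k$ be separated by nonempty gaps $G_i$, and let $W$ be their hull. The multiplication map $j:\mathcal O_{I_1}\otimes\dots\otimes\mathcal O_{I_k}\to\mathcal O_W$ is a \*-isomorphism onto the commutant of the algebras $\mathcal O^0_{G_i}$.

**(F3)** Let $I,J$ be disjoint and separated by at most one site, with hull $W$. The trace-preserving conditional expectation $F:\mathcal O_W^0\to\mathcal O^0_I\otimes\mathcal O^0_J$ satisfies $z\le C_0F(z)$ for $z\ge0$. The constant $C_0$ depends only on $\mathcal C$ and $V$.

### B. Symmetric Channels

A **gate** on $I$ is a channel with Kraus operators $K_i\in\mathcal O^0_I$, so that it is strongly symmetric. It acts on $\mathcal O$ by the ucp map
$$\mathsf T(x)=\sum_i(K_i^\dagger\otimes1_b)\,x\,(K_i\otimes1_a).$$
Operators commuting with $\mathcal O_I^0$ can be pulled out of $\mathsf T$. These include strings that pass across $I$. We write $\omega\mathsf T=\omega\circ\mathsf T$, so products of gates act on states from left to right.

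The **twirl** $\mathsf E_I$ is the Haar average over conjugation by unitaries of $\mathcal O^0_I$. It projects onto the commutant of $\mathcal O^0_I$.

A circuit is a finite sequence of layers of gates with disjoint supports. Its **range** $\Lambda$ is the sum over layers of the largest gate length. It maps $\mathcal O_I$ into $\mathcal O_{I^{+\Lambda}}$, and $\Phi(x^\dagger y)=\Phi(x)^\dagger\Phi(y)$ whenever the enlarged supports of $x$ and $y$ are disjoint.

Following [11], a circuit is **locally reversible** on a state if each gate, applied alone to the state entering its layer, can be undone by another gate. The supports of these pairs of gates must remain disjoint within a layer.

### C. Area-Law States

In the thermodynamic limit, a symmetric density matrix is a state $\omega$ on $\mathcal O^0$. The locally indistinguishable members of a multiplet in [3] all give the same $\omega$.

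Let $\rho_I$ be the density of $\omega$ on $\mathcal O_I^0$ with respect to the normalized categorical trace, and put $S(\rho)=-\mathrm{tr}\,\rho\log\rho$ and $S_I=S(\rho_I)$. For adjacent intervals the mutual information is
$$\mathcal I(I{:}J)=D(\rho_{IJ}\|\rho_I\otimes\rho_J)=S_I+S_J-S_{IJ}.$$
By monotonicity of the relative entropy $D$, it grows with $I$ and $J$.

We call $\omega$ an **area-law state** if it has the following properties.

1. **Periodicity:** it is invariant under a translation $\tau$. We group sites so that $\tau$ is the unit shift.
2. **Clustering:** $\omega(x\,\tau^ny)\to\omega(x)\omega(y)$ as $n\to\infty$, for $x,y\in\mathcal O^0$.
3. **Area law:** $\mathcal I_\infty=\sup_{I,J}\mathcal I(I{:}J)<\infty$.

Clustering is imposed only on symmetric operators, so ordinary symmetry breaking and SWSSB are both allowed.

The usual area law implies property 3. Restricting to $\mathcal O^0_I\otimes\mathcal O^0_J$ lowers the mutual information, up to a constant for the shared link of an anyon chain. Passing to $\mathcal O^0_{IJ}$ then raises it by at most $\log C_0$, by (F3). In particular, property 3 holds when the canonical purification is a gapped ground state of bounded degeneracy [17], which is the definition of a gapped mixed state in [3].

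Set
$$\gamma(r)=\mathcal I_\infty-\mathcal I(I{:}J),\qquad|I|=|J|=r.\tag{2.3}$$
Then $\gamma(r)\searrow0$. This quantity is a sum of two conditional mutual informations with buffer $r$, and its exponential decay expresses a finite Markov length. We assume no rate.

## III. The Condensate of a Mixed State

Throughout this section $\omega$ is an area-law state.

### A. Consequences of the Area Law

Let $\nu$ be the state with densities $\rho_{[-n,0]}\otimes\rho_{[1,n]}$. Let $\sigma_+$ be the ucp map that traces out the sites $\le0$ against their density. It satisfies $\sigma_+(xy)=\sigma_+(x)y$ for $y\in\mathcal O_{[1,\infty)}$. Its mirror image $\sigma_-$ traces out the sites $\ge1$, and $\nu=\omega\sigma_+=\omega\sigma_-$.

**Finite-rank approximation.** For each $\delta>0$ there are $m$ and $w\in\mathcal O^0_{[-m,m]}$ such that
$$|\omega(z)-\nu(wz)|\le\delta\|z\|\tag{3.1}$$
for all $z\in\mathcal O^0$ commuting with $\mathcal O^0_{[-m,m]}$.

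To prove this, apply data processing to the measurement $\{z,1-z\}$ with $0\le z\le1$. It gives
$$\omega(z)\log\frac1{\nu(z)}\le\mathcal I_\infty+\log2 .$$
Thus $\nu(z)\to0$ forces $\omega(z)\to0$. By Kaplansky's density theorem, $\omega$ vanishes on every projection of the bidual on which $\nu$ vanishes. Hence $\omega$ is normal in the GNS representation of $\nu$.

It follows that $\omega$ is a norm limit of finite sums $\sum_i\nu(u_i^\dagger\,\cdot\,v_i)$ with local $u_i,v_i$. Choose $[-m,m]$ to contain their supports and put $w=\sum_iu_i^\dagger v_i$.

**Uniform clustering.** For $x\in\mathcal O^0$ with $\omega(x)=0$,
$$\sup\{|\omega(xy)|:\ y\in\mathcal O^0_{[n,\infty)},\ \|y\|\le1\}\longrightarrow0 .\tag{3.2}$$
Indeed, translate so that $y\in\mathcal O^0_{[m+1,\infty)}$ and $x$ becomes $x_n=\tau^{m+1-n}x$. By (3.1), for large $n$ the correlator is within $\delta\|x\|$ of
$$\nu(x_nwy)=\omega\big(x_n\,\sigma_-(wy)\big).$$
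The operators $\sigma_-(wy)$ lie in a bounded subset of the finite-dimensional space $\mathcal O^0_{[-m,0]}$. By clustering, this expression tends to zero uniformly in $y$. Since $\delta$ is arbitrary, (3.2) follows.

### B. The Algebra at Infinity

Let $H_a$ be the Hilbert space obtained from $\mathcal O(1,a)$ with inner product $\omega(x^\dagger y)$, and let $\Omega\in H_1$ be the class of the identity. Represent $x\in\mathcal O(a,b)$ by the operators
$$x\otimes1_c:H_{a\otimes c}\to H_{b\otimes c}$$
for all simple $c$ at once. The functors $\otimes1_c$ then extend continuously to weak closures. We define the **condensate** by
$$\mathcal A(a,b)=\bigcap_n\overline{\mathcal O_{[n,\infty)}(a,b)}^{\ \rm weak}.\tag{3.3}$$
It is a C\*-algebra in $\mathcal Z$ and does not change when sites are grouped. We check that it is condensable.

**Commutativity.** An element $t\in\mathcal A(1,b)$ satisfies $t\cdot x=\beta(x\cdot t)$ for every local $x$, by (2.2). By weak continuity the same holds for $x\in\mathcal A(1,a)$.

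Applying the relation to $\Omega$ gives $(t\otimes1)x\Omega=\beta(x\otimes1)t\Omega$. Hence $t\Omega=0$ implies $t=0$.

**Connectedness.** Let $t\in\mathcal A^0$. By Kaplansky's theorem and (3.2), $t\Omega$ is orthogonal to $x\Omega$ whenever $\omega(x)=0$. So $t\Omega$ is a multiple of $\Omega$, and $t$ is a scalar.

**Finiteness.** For $t,t'\in\mathcal A(1,a)$, the scalar $t^\dagger t'$ is an inner product. Orthonormal elements $t_i$ give nonzero orthogonal projections $t_it_i^\dagger\le1_a$.

The normalized partial trace over $a$ obeys $z\le d_a^2\,\mathrm{tr}_a(z)\otimes1_a$ for $z\ge0$ [18]. The scalars $\mathrm{tr}_a(t_it_i^\dagger)$ are therefore at least $d_a^{-2}$, and they sum to at most one. Thus $\dim\mathcal A(1,a)\le d_a^2$.

**Expectation values in the condensate.** Translation acts on $\mathcal A$ by an automorphism. The automorphism group is a compact Lie group. Its Lie algebra vanishes, because derivations of a separable algebra are inner and $\mathcal A^0=\mathbb C$. So the group is finite, and after grouping sites again $\tau$ acts trivially on $\mathcal A$. All lengths refer to these grouped sites.

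For $x\in\mathcal O(1,a)$, every weak limit point of $\tau^nx$ as $n\to+\infty$ lies in $\mathcal A(1,a)$. Its inner product with any $t\in\mathcal A(1,a)$ is $\langle t\Omega,x\Omega\rangle$, so the limit point is unique. After bending lines we obtain a ucp map
$$\phi:\mathcal O\to\mathcal A,\qquad\phi(x)=\text{weak-}\!\lim_{n\to\infty}\tau^nx .\tag{3.4}$$
It satisfies $\phi\tau=\phi$ and restricts to $\omega$ on $\mathcal O^0$.

On $H_a$, the translations converge weakly to the finite-rank projection $P$ onto $\mathcal A(1,a)\Omega$, and $\phi(x)\Omega=Px\Omega$. In particular $\phi$ is surjective. It is also asymptotically multiplicative:
$$\phi(x\cdot\tau^qy)\longrightarrow\phi(x)\cdot\phi(y)\qquad(q\to\infty).\tag{3.5}$$
To see this, apply the left side to $\Omega$. It tends to $P(x\cdot\phi(y))\Omega$. This vector is the weak limit of $(\tau^nx\cdot\phi(y))\Omega$, which is $(\phi(x)\cdot\phi(y))\Omega$.

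### C. Factorization of String Correlators

Equation (3.5) concerns fixed operators. The circuit needs an estimate that is uniform in the size of their supports.

Let $\mathcal B=\mathcal O_{(-\infty,0]}\otimes\mathcal O_{[1,\infty)}$, and let $j_{p,q}=j\circ(\tau^{-p}\otimes\tau^q)$ place its two factors on either side of a gap of $p+q$ sites. The state $\omega_{p+q}=\omega\circ j_{p,q}$ on $\mathcal B^0$ depends only on $p+q$. We claim that
$$\alpha(g):=\sup_{g',g''\ge g}\|\omega_{g'}-\omega_{g''}\|\searrow0 .\tag{3.6}$$

**One fixed endpoint.** Fix $x\in\mathcal O(1,a)$. We first show that, as $q,q'\to\infty$,
$$\omega(x^\dagger\tau^qy)-\omega(x^\dagger\tau^{q'}y)\to0$$
uniformly over $y\in\mathcal O_{[1,\infty)}(1,a)$ with $\|y\|\le1$.

Otherwise some bounded sequence $\tau^{q_n}y_n-\tau^{q'_n}y_n$ has a weak limit point $t\in\mathcal A(1,a)$ with $\langle x\Omega,t\Omega\rangle\ne0$. Each term of the sequence is orthogonal to the translation-invariant vectors $\mathcal A(1,a)\Omega$. So $t\Omega=0$, a contradiction.

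**General operators.** Take $\delta,m,w$ as in (3.1), and let $p=m+1$ and $q>m$. Any $z\in\mathcal B^0$ is a finite sum of terms $x^\dagger y$, with $x$ in the left factor and $y$ in the right one. By (3.1), $\omega_{p+q}(z)$ is within $\delta\|z\|$ of $\omega(z_q)$, where
$$z_q=\sigma_+\big(w\,j_{p,q}(z)\big)=\sum\sigma_+(w\,\tau^{-p}x^\dagger)\,\tau^qy .$$

The first factor in each term lies in $\mathcal O_{[1,m]}$. Let $\lambda$ be the ucp extension of the trace on $\mathcal O^0_{[1,m]}$. For simple $a$, choose a basis $e_{a,i}$ of $\mathcal O_{[1,m]}(1,a)$ with $\lambda(e_{a,i}e_{a,k}^\dagger)=\delta_{ik}1_a$. Expanding in this basis gives
$$z_q=\sum_{a,i}e_{a,i}^\dagger\,\tau^qy_{a,i},$$
with $y_{a,i}$ independent of $q$.

The coefficients are $\tau^qy_{a,i}=(\lambda\otimes\mathrm{id})\,j^{-1}(e_{a,i}z_q)$. By (F1) and (F2), they satisfy $\|y_{a,i}\|\le\|e_{a,i}\|\,\|w\|\,\|z\|$. We can now apply the previous step to the finitely many $e_{a,i}$. This gives $\lim_g\alpha(g)\le2\delta$ and proves (3.6).

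**Many intervals.** Let $I_1<\dots<I_k$ have arbitrary lengths and gaps of at least $g$ sites. Send the gaps to infinity one after another. Each step changes the state by at most $\alpha(g)$, and (3.5) identifies the limit. As states on $(\mathcal O_{I_1}\otimes\dots\otimes\mathcal O_{I_k})^0$,

$$\boxed{\ \big\|\,\omega\circ j-\mu\circ\phi^{\otimes k}\,\big\|\le(k-1)\,\alpha(g)\ }\tag{3.7}$$

Thus distant intervals are correlated only through the multiplication of the condensate.

### D. A Local Copy of the Condensate

Fix a norm on the finite-dimensional space of maps $\mathcal A\to\mathcal A$. We claim that
$$\eta(n):=\min\{\|\phi s-\mathrm{id}\|:\ s:\mathcal A\to\mathcal O_{[1,n]}\text{ ucp}\}\searrow0 .\tag{3.8}$$

For $\xi\in\mathcal A(a,b)$, let $\hat\xi:\mathcal A\otimes a\to\mathcal A\otimes b$ be the corresponding module map, viewed as a morphism of $\mathcal Z$. The normalized comultiplication defines an isometry $t\in\mathcal A(1,\mathcal A)$. Since $\hat\xi$ is a module map,
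$$(t^\dagger\otimes1_b)\,\hat\xi\,(t\otimes1_a)=\xi .$$

By Kaplansky's theorem, $t$ is a strong limit of local contractions $y\in\mathcal O(1,\mathcal A)$. Let $\epsilon$ be the unique state of $\mathcal A$ and define
$$s_y(\xi)=(y^\dagger\otimes1_b)\,\hat\xi\,(y\otimes1_a)+\big((1-y^\dagger y)\otimes1_b\big)\epsilon(\xi).$$
This map is ucp, and $s_y(\xi)\to\xi$ weakly. Since $P$ has finite rank, $\phi s_y\to\mathrm{id}$. Translating $y$ into $[1,n]$ proves (3.8).

We write $s_I$ for a minimizer translated to an interval $I$.

## IV. Circuits Between Mixed States

Primed quantities refer to $\omega'$. We use a common unit cell for the two states.

### A. Two Elementary Gates

**Writing gate.** For every ucp map $f:\mathcal O_I\to\mathcal O_I$ there is a gate $\mathsf T^f$ on $I^{+1}$ that restricts to $f$ on $\mathcal O_I$.

The algebra $\mathcal O_I$ is the internal endomorphism algebra of $Y=V^{\otimes I}$ in the $\mathcal Z$-module category $\mathcal C$. The covariant Stinespring theorem [19] gives a unitary $\mathcal Z$-module functor $\Gamma:\mathcal C\to\mathcal C$ and an isometry $\kappa:Y\to\Gamma(Y)$ with
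$$f(x)=(\kappa^\dagger\otimes1_b)\,\Gamma(x)\,(\kappa\otimes1_a).$$
The category of such functors is $\mathcal C\boxtimes\mathcal C^{\rm op}$ [20]. That is, $\Gamma=\bigoplus_iu_i\otimes(-)\otimes v_i$, with module structure given by the half-braiding. So $\kappa$ has components $\kappa_i:Y\to u_i\otimes Y\otimes v_i$.

Because $V$ contains every simple object, there are morphisms $p_{ik}:V\otimes u_i\to V$ and $q_{il}:v_i\otimes V\to V$ with $\sum_kp_{ik}^\dagger p_{ik}=1$ and $\sum_lq_{il}^\dagger q_{il}=1$. Take the Kraus operators
$$K_{ikl}=(p_{ik}\otimes1_Y\otimes q_{il})(1_V\otimes\kappa_i\otimes1_V).\tag{4.1}$$
For $x\in\mathcal O_I$ the sums over $k$ and $l$ collapse, by naturality of the half-braiding. What remains is $f(x)$.

**Repair gate.** For every interval $G$ and every $r$ there is a gate $\mathsf R_G$ on $G^{+r}$ whose image commutes with $\mathcal O^0_G$, and
$$\|\omega\mathsf R_G-\omega\|\le\sqrt{8\gamma(r)} .\tag{4.2}$$
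The bound is independent of the length of $G$.

We use the universal recovery theorem [21]. For a channel $\mathsf E$ and a density $\sigma$, an average $\mathsf P$ of rotated Petz maps, depending only on $\mathsf E$ and $\sigma$, satisfies
$$\tfrac14\|\rho-\mathsf P(\mathsf E\rho)\|_1^2\le D(\rho\|\sigma)-D(\mathsf E\rho\|\mathsf E\sigma)=:\Delta$$
whenever $\mathrm{supp}\,\rho\subseteq\mathrm{supp}\,\sigma$.

Write $B=G^{+r}=B_-GB_+$, and let $W=W_-GW_+$ be any larger interval. Take $\mathsf E=\mathsf E_G$, $\rho=\rho_W$ and $\sigma=\rho_B$, viewed as an element of $\mathcal O^0_W$. The categorical trace differs from the matrix trace by a central weight, which cancels in the Petz maps.

The Kraus operators of $\mathsf P$ are multiples of $\rho_B^{(1+it)/2}\,u\,(\mathsf E\rho_B)^{-(1+it)/2}$, with $t$ real and $u\in\mathcal O^0_G$ unitary. We complete them by the projector onto the kernel of $\mathsf E\rho_B$. All of these lie in $\mathcal O_B^0$ and do not depend on $W$. Define $\mathsf R_G$ to be the twirl followed by $\mathsf P$.

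It remains to bound
$$\Delta=S_B-S_W-S(\mathsf E\rho_B)+S(\mathsf E\rho_W).$$
Restriction from $W$ to $B$ gives $D(\mathsf E\rho_W\|\rho_{W_-}\rho_{W_+})\ge D(\mathsf E\rho_B\|\rho_{B_-}\rho_{B_+})$, that is,
$$S(\mathsf E\rho_W)-S(\mathsf E\rho_B)\le S_{W_-}+S_{W_+}-S_{B_-}-S_{B_+}.$$
Inserting this and regrouping the entropies, we find
$$\Delta\le\big[\mathcal I(W_-{:}GW_+)-\mathcal I(B_-{:}GW_+)\big]+\big[\mathcal I(B_-G{:}W_+)-\mathcal I(B_-G{:}B_+)\big].$$
Each bracket is at most $\gamma(r)$. Since $W$ is arbitrary, (4.2) follows.

The image of $\mathsf R_G$ commutes with $\mathcal O^0_G$, so every gate $\mathsf T$ on $G$ satisfies
$$\mathsf T\mathsf R_G=\mathsf R_G .\tag{4.3}$$

### B. Conversion

Let $\iota:\mathcal A\to\mathcal A'$ be an embedding. Divide the chain periodically as
$$\cdots\ \big|\ I_i\ \big|\ \text{wall}\ \big|\ J_i\ \big|\ \text{wall}\ \big|\ I_{i+1}\ \big|\ \cdots$$
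with $|I_i|=|J_i|=2\ell$ and walls of length $\ell$. Let $\mathsf E$ be the twirl over all walls. By (F1) and (F2) we can define a hybrid state
$$\omega_h=\mu'\circ(\cdots\otimes\iota\phi\otimes\phi'\otimes\iota\phi\otimes\cdots)\circ j^{-1}\circ\mathsf E,\tag{4.4}$$
where $\iota\phi$ acts on each $I_i$ and $\phi'$ on each $J_i$. A local operator involves only finitely many factors.

We pass from $\omega'$ to $\omega_h$ and then to $\omega$. An interval of $N$ sites, together with its light cone, meets $k=O(1+N/\ell)$ periods.

**First layer.** Put $f_i=s'_{I_i}\iota\phi:\mathcal O_{I_i}\to\mathcal O_{I_i}$. Let $\mathsf T_i$ be the writing gate $\mathsf T^{f_i}$ followed by the twirls of the two adjacent walls. It is supported on $I_i^{+\ell}$. The layer $\mathsf T=\prod_i\mathsf T_i$ satisfies
$$\mathsf T=j\circ(\cdots\otimes f_i\otimes\mathrm{id}\otimes f_{i+1}\otimes\cdots)\circ j^{-1}\circ\mathsf E .$$

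Apply (3.7) to $\omega'$. Up to an error $O(k\alpha'(\ell))$, the state $\omega'\mathsf T$ equals (4.4) with $\iota\phi$ replaced by $\phi's'\iota\phi$.

Now replace $\phi's'$ by the identity, one factor at a time. Each difference is a ucp map into $\mathcal A'^{\otimes3}$ followed by $\mu'\circ(\mathrm{id}\otimes(\phi's'-\mathrm{id})\otimes\mathrm{id})$. Its norm is therefore $O(\eta'(\ell))$, with a constant depending only on $\mathcal A'$. Hence
$$\|\omega'\mathsf T-\omega_h\|_N=O\big(k\,[\alpha'(\ell)+\eta'(\ell)]\big).\tag{4.5}$$

**Second layer.** Let $\mathsf R_i$ be the repair gate of $\omega$ for $G=J_i^{+\ell}$ and $r=\ell$. The supports $J_i^{+2\ell}$ are disjoint and have length $6\ell$. Put $\mathsf R=\prod_i\mathsf R_i$.

The image of $\mathsf R$ commutes with all symmetric operators between consecutive $I_i$. By (F2) it lies in $j(\bigotimes_i\mathcal O_{I_i})$. On this algebra $\omega_h$ equals $\mu'\circ(\iota\phi)^{\otimes k}$. Since $\iota$ is a homomorphism, this is the state $\mu\circ\phi^{\otimes k}$.

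So (3.7) for $\omega$ gives $\|\omega_h\mathsf R-\omega\mathsf R\|_N=O(k\alpha(\ell))$. Applying (4.2) gate by gate gives $\|\omega\mathsf R-\omega\|_N=O(k\sqrt{\gamma(\ell)})$.

Together with (4.5), this proves (1.1) for $\Phi=\mathsf T\mathsf R$. We may take
$$\varepsilon=C\big(\alpha+\alpha'+\eta+\eta'+\sqrt\gamma+\sqrt{\gamma'}\big).\tag{4.6}$$

### C. Reversibility

By (4.2) and (4.3), the gate $\mathsf T_i$ is undone by the repair gate of $\omega'$ for $G=I_i^{+\ell}$ and $r=\ell$. These repair gates have disjoint supports.

For the second layer, suppose that $\iota$ is an isomorphism. Then (4.4) is unchanged if we exchange the two states, exchange $I_i$ with $J_i$, and replace $\iota$ by $\iota^{-1}$. The first-layer construction therefore also gives gates $\mathsf T'_i$ on $J_i^{+\ell}$ with
$$\omega\mathsf T'\approx\omega_h\approx\omega'\mathsf T .$$
Here $\approx$ denotes an error of the form (1.1).

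The gate $\mathsf R_i$ commutes with $\mathsf T'_n$ for $n\ne i$. Using (4.3) and (4.2),
$$\omega\mathsf T'\,\mathsf R_i\mathsf T'_i=\omega\,\mathsf T'_i\mathsf R_i\,\mathsf T'=\omega\mathsf R_i\mathsf T'\approx\omega\mathsf T' .$$
Hence $\mathsf T'_i$ undoes $\mathsf R_i$ on the state $\omega'\mathsf T$ that enters the second layer. This proves part 2.

### D. Obstruction

Suppose that no $\delta,n_0$ as in part 3 exist. Then for each $n$ there is a circuit $\Phi_n$ of range $\Lambda_n$ with error at most $1/n$ on an interval of at least $2\Lambda_n+3n$ sites. We construct an embedding.

Let $I$ and $J$ be the first and last $n$ sites of that interval. Their light cones are at least $n$ sites apart. Define ucp maps $\mathcal A\to\mathcal A'$ by
$$f_n=\phi'\Phi_ns_I,\qquad h_n=\phi'\Phi_ns_J .$$
For $t\in\mathcal A(1,a)$, up to errors that vanish as $n\to\infty$,
$$f_n(t)^\dagger h_n(t)\simeq\omega'\Phi_n\big(s_I(t)^\dagger s_J(t)\big)\simeq\omega\big(s_I(t)^\dagger s_J(t)\big)\simeq t^\dagger t .$$
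The first step is (3.7) for $\omega'$, which applies however large the light cones are. The second step is the assumption on $\Phi_n$. The third is (3.7) and (3.8) for $\omega$.

The ucp maps $\mathcal A\to\mathcal A'$ form a compact set. Along a subsequence we obtain limits $f,h$ with $f(t)^\dagger h(t)=t^\dagger t$.

The Kadison–Schwarz inequality gives $f(t)^\dagger f(t)\le t^\dagger t$ and $h(t)^\dagger h(t)\le t^\dagger t$. All these quantities are scalars, so the Cauchy–Schwarz inequality forces
$$f(t)^\dagger f(t)=t^\dagger t=f(t^\dagger t).$$
Thus $f$ is injective, and every $t$ lies in its multiplicative domain, meaning $f(xt)=f(x)f(t)$ for all composable $x$. In particular $f(t'\cdot t)=f(t')\cdot f(t)$. So $f$ is an embedding, which proves part 3.

### E. Realization

Representatives for each algebra are described in [6]. We give a version whose condensate is easy to compute.

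Given $\mathcal A$, choose $n$ such that $V^{\otimes n}$ contains $\mathcal A$ as an object of $\mathcal C$. Compress $\mathcal O_{[1,n]}(a,b)$ to $\mathrm{Hom}_{\mathcal C}(\mathcal A\otimes a,\mathcal A\otimes b)$. Then apply the trace-preserving conditional expectation onto the subspace $\mathcal A(a,b)$.

This expectation commutes with $\otimes1_c$, because both $\otimes1_c$ and its adjoint, the partial trace over $c$, preserve these subspaces. We obtain a surjective ucp map $\phi_0:\mathcal O_{[1,n]}\to\mathcal A$.

Divide the chain into intervals of $n$ sites separated by walls of one site, and set
$$\psi=\mu\circ(\cdots\otimes\phi_0\otimes\phi_0\otimes\cdots)\circ j^{-1}\circ\mathsf E,\qquad\omega_{\mathcal A}=\psi|_{\mathcal O^0}.\tag{4.7}$$
The map $\psi:\mathcal O\to\mathcal A$ is ucp, surjective and periodic. It is multiplicative on operators separated by a wall. Hence $\omega_{\mathcal A}$ clusters.

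For intervals $I,J$ on the two sides of a wall, (F3) shows that the density on their hull is at most $C_0\,\rho_I\otimes1\otimes\rho_J$. The mutual information is the least relative entropy to a product density, so $\mathcal I_\infty\le\log C_0$. Thus $\omega_{\mathcal A}$ is an area-law state.

Finally, its map $\phi$ satisfies
$$\phi(x)^\dagger\phi(y)=\lim_q\omega_{\mathcal A}(x^\dagger\tau^qy)=\psi(x)^\dagger\psi(y).$$
So $\psi(x)\mapsto\phi(x)$ is a well-defined \*-preserving bijection from $\mathcal A$ to the condensate. It is multiplicative by (3.5). This proves part 4 and completes the proof of the theorem.

## V. Examples

### A. Strong Ising Symmetry

The condensable algebras form a chain,
$$1\subset1\oplus\psi\bar\psi\subset1\oplus\psi\bar\psi\oplus\sigma\bar\sigma,$$
where $\psi$ and $\sigma$ now denote the Ising anyons. These correspond to the three phases found in [3]. By the theorem, every area-law state belongs to exactly one of them, and symmetric channels can only move toward the smaller algebras.

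### B. Strong $S_3$ and $\mathsf{Rep}(S_3)$ Symmetry

In the anyon notation of [3] there are eight condensable algebras [2]. One is the trivial algebra, which embeds in all others. The remaining seven are related as follows.

| Non-Lagrangian algebra | Lagrangian algebras containing it |
|---|---|
| $1\oplus P$ | $1\oplus P\oplus2E$ and $1\oplus P\oplus2a$ |
| $1\oplus E$ | $1\oplus P\oplus2E$ and $1\oplus E\oplus b$ |
| $1\oplus a$ | $1\oplus P\oplus2a$ and $1\oplus a\oplus b$ |

There are therefore exactly eight phases. For $\mathsf{Rep}(S_3)$, any state in the symmetric phase $1\oplus P\oplus2E$ can be converted into any state with condensate $1\oplus P$, $1\oplus E$ or $1$. It cannot be converted into a state with condensate $1\oplus a$.

### C. Strong $A_4$ Symmetry

Let $n_{ab}$ be the multiplicity of $a_L\bar b_R$ in a doubled Lagrangian algebra. The conditions in the first version of [3] read
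$$n_{ab}=n_{ba},\qquad n_{ab}\le n_{aa}n_{bb}.\tag{5.1}$$
We show that they can have more solutions than there are phases. This concerns (5.1) only. The comparison in [6] uses the second version of [3].

A condensable algebra $\mathcal A$ and a braided autoequivalence $\pi$ of the reduced topological order give a doubled Lagrangian algebra whose part in the left layer is $\mathcal A$ [22]. Its multiplicity matrix is $n=b\pi b^T$, where $b$ is the branching matrix. The choice $\pi=\mathrm{id}$ obeys (5.1) by Cauchy–Schwarz and integrality. It gives one solution per phase.

For $A_4$, condense the three abelian charges. The reduced order is $\mathcal Z(\mathsf{Vec}_{\mathbb Z_2\times\mathbb Z_2})$, a product of two three-fermion theories with fermions $f_i$ and $f'_i$, $i\in\mathbb Z_3$. The five anyons of dimension three branch into the orbits
$$F=\{f_i\},\qquad F'=\{f'_i\},\qquad B_k=\{f_if'_{i+k}\}.$$

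Let $\pi$ send $f_i$ to $f_{-i}$ and fix each $f_i'$. Then $n_{FF}=n_{F'F'}=3$. The blocks of $n$ on the abelian charges and on the $B_k$ are $3\times3$ matrices of ones, and all other entries vanish.

This matrix satisfies (5.1) and is even positive semidefinite. The choice $\pi=\mathrm{id}$ has the same left part but gives $n_{B_kB_l}=3\delta_{kl}$. So this is an additional solution, beyond the one per phase.

## VI. Discussion and Outlook

For periodic, clustering states with an area law, long-range string order is a complete invariant of the phase. The Hasse diagram of condensable algebras gives exactly the conversions allowed by strongly symmetric channels. The proof needs no parent Hamiltonian, matrix product form or decay rate.

The result has three limitations. Errors are measured on intervals of the infinite chain, so the global charge sector of a finite ring is not tracked. Without decay rates we obtain only sublinear range. Finally, all gates are strongly symmetric.

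It would be interesting to extend the argument to the weak duality symmetries of [3], and to identify a condition replacing the area law in the higher-dimensional proposal of [6].

## Appendix A: Algebras of String Operators

**(F1).** Let $B'$ be finite-dimensional, which is enough for local operators. Represent $(B\otimes B')(a,b)$ inside $B(B'\otimes a,B'\otimes b)$. Here $B'$ acts by module maps, and elements of $B$ are braided past the extra $B'$ line.

This \*-representation is faithful because the regular representation $B'\to\overline{B'}\otimes B'$ is injective. In it, $f\otimes\mathrm{id}$ is a restriction of $f$ and is therefore positive. The same argument applies to $\mathrm{id}\otimes f$.

**(F2).** First take two intervals, with objects $Y$ and $Y'$. The gap contains every simple object. So an element of the commutant is a family of morphisms $YuY'a\to YuY'b$ that is natural in $u\in\mathcal C$. After bending lines it is a natural family $\bar YYu\to uQ$, where $Q=Y'b\bar a\bar Y'$.

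The right adjoint of the forgetful functor $\mathcal Z\to\mathcal C$ sends $Q$ to $\bigoplus_uuQ\bar u$ [20]. Equivalently, the half-braidings identify the space of such families with
$$\bigoplus_{c\in\mathrm{Irr}\,\mathcal Z}\mathrm{Hom}_{\mathcal C}(\bar YY,c)\otimes\mathrm{Hom}_{\mathcal C}(c,Q)\cong\bigoplus_c\mathcal O_{I_1}(1,c)\otimes\mathcal O_{I_2}(c\otimes a,b).$$
The right side is $(\mathcal O_{I_1}\otimes\mathcal O_{I_2})(a,b)$, and the identification is $j$. For more intervals, remove the gaps one at a time.

**(F3).** The algebra $\mathcal O^0_W$ acts faithfully on
$$\bigoplus_{u,v}\mathrm{Hom}(u,V^{\otimes I})\otimes\mathrm{Hom}(v,V^{\otimes J})\otimes N_{uv},$$
where $N_{uv}$ is the sum of the fusion spaces of $u$, $v$ and the intermediate site, if there is one.

The map $F$ removes the blocks that are off-diagonal in $(u,v)$, and then evaluates a faithful state on each $\mathrm{End}(N_{uv})$. The number of blocks and these states do not depend on $I$ and $J$. Each operation therefore dominates a fixed positive multiple of its input.

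## Appendix B: Polylogarithmic Range

Assume that $\alpha$ and $\gamma$ decay exponentially for both states. The first condition is a finite correlation length for patch operators, in trace norm. The second is a finite Markov length. By (4.6), only $\eta$ remains to be bounded. We do this by a majority vote.

Let $\Pi\in(\mathcal A\otimes\mathcal A)^0$ be the central projection complementary to the kernel of $\mu$. Write $\xi_i$ for $\xi$ placed in the $i$th factor. Then $\Pi\xi_1=\Pi\xi_2$ and $\mu(\Pi)=1$. Define a unital \*-homomorphism
$$M:\mathcal A\to\mathcal A^{\otimes3},\qquad M(\xi)=\Pi\xi_1+(1-\Pi)\xi_3 .$$

Let $\Theta=\mu\circ(f_1\otimes f_2\otimes f_3)$, where the $f_i$ are ucp and two of them are the identity. Those two factors lie in the multiplicative domain of $\Theta$.

- If $f_1=f_2=\mathrm{id}$, then $\Theta(\Pi)=1$ and $\Theta M(\xi)=\xi$.
- In the other two cases, $\Theta M(\xi)=\Theta(\Pi)\xi+(1-\Theta(\Pi))\xi=\xi$.

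The terms linear in $f-\mathrm{id}$ therefore cancel, and
$$\mu f^{\otimes3}M=\mathrm{id}+O(\|f-\mathrm{id}\|^2).$$

Place three optimal maps $s$ on intervals of $n$ sites, with gaps of $n$ sites, and consider $j\,s^{\otimes3}M$. The maps $\phi j$ and $\mu\phi^{\otimes3}$ differ by $O(\alpha(n))$. To see this, apply (3.7) with a distant fourth interval holding fixed preimages under $\phi$ of a basis of $\mathcal A(1,a)$. Consequently
$$\eta(5n)\le C\eta(n)^2+C\alpha(n).$$

By (3.8), we can choose $n_1$ so large that $2C\eta(n_1)\le e^{-1}$ and $4C^2\alpha(5^kn_1)\le e^{-2^{k+1}}$ for all $k\ge0$. Induction then gives $2C\eta(5^kn_1)\le e^{-2^k}$.

It follows that $\varepsilon(\ell)\le C'\exp(-c\,\ell^{\log_52})$ for some $c>0$. Since $\log_52>1/3$, gates of length $O(\log^3(N/\delta))$ achieve error $\delta$ on $N$ sites.
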